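\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{question}{Question}[section]

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\numberwithin{equation}{section}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\BC}{{\mathbb C}}
\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tw}[1]{\langle #1\rangle}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Vojta's Inequality for Generic Hypersurfaces]{On Vojta's Inequality for Generic Hypersurfaces of Large Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction and Statement of Results}

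The comparison of the genus of a curve on a hypersurface with its
canonical degree goes back to Clemens \cite{Cl}. We put the problem in the
following form.

\begin{question}\label{q1}
Let $X\subset\PP^n$, $n\ge 3$, be a very general complex hypersurface of
degree $d$. What is the least real number $\delta(n,d)$ such that
\[
K_X\cdot C\le 2g-2+\delta(n,d)\deg C
\]
for every irreducible curve $C\subset X$, where $g$ is the geometric genus
of $C$? In particular, is $\delta(n,d)$ smaller than any given $\eps>0$ once
$d$ is large?
\end{question}

The second half of the question is the large degree form of a conjecture of
Vojta. Let $K$ be the function field of a smooth complex projective curve
$B$, let $X\subset \PP^n_K$ be a smooth projective variety and let $D$ be a
normal crossing divisor on $X$. A point $P\in (X\setminus D)(\overline K)$ of
degree $r$ gives a smooth projective curve $Y$ with function field $K(P)$
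and a map $\varphi=(\pi,f):Y\to B\times\PP^n$. Its height and discriminant are
\[
h(P)=\frac{\deg f^*\CO(1)}{r},\qquad
d_K(P)=\frac{2g(Y)-2}{r}-(2g(B)-2).
\]
The truncated counting function $N^{(1)}(D,P)$ is $1/r$ times the number of
points of $Y$ sent to the closure of $D$. Vojta's conjecture \cite{V2} says
that for every $\eps>0$ the inequality
\begin{equation}\label{vojta}
h_{K_X+D}(P)\le N^{(1)}(D,P)+d_K(P)+\eps\, h(P)+O(1)
\end{equation}
holds for the points of bounded degree outside a proper closed subset. For
$\dim X=1$ this is a theorem of Yamanoi \cite{Y}. In higher dimension the
coefficient $1$ in front of $d_K(P)$ is delicate: if the bound on the degree
is dropped, \eqref{vojta} fails on certain Shimura varieties \cite{ACG}.

We use the following notion of genericity, which makes sense over $K$ as
well as over $\BC$.

\begin{defn}
A finite collection of homogeneous polynomials over a field of
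characteristic zero is {\it generic\/} if the coefficients of all the
monomials in all the polynomials are algebraically independent over $\BQ$.
\end{defn}

A very general collection over $\BC$ is generic. The basic estimate for
Question \ref{q1} is the following \cite{Cl}.

\begin{thm}[Clemens]\label{tcl}
$\delta(n,d)\le n-2$.
\end{thm}

Ein \cite{E1,E2} extended it to subvarieties of complete intersections.
Voisin \cite{Voi} gained one unit for $n\ge 4$, and further gains for larger
$n$ are due to Pacienza \cite{P}, Clemens and Ran \cite{ClR}, and Coskun and
Riedl \cite{CR2}. For surfaces, Xu \cite{Xu} showed that Clemens' inequality is
strict for each curve, and Coskun and Riedl \cite{CR1} obtained
$\delta(3,d)\le 1-1/d$. Recently Lou and Zhao \cite{LZ} and Seo \cite{S} have
completed the list of algebraically hyperbolic very general hypersurfaces
and complete intersections. As far as we know, however, no upper bound for
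$\delta(n,d)$ that tends to zero with growing $d$ has been available for any
$n\ge3$.

We answer the second half of Question \ref{q1} affirmatively in every
dimension. Here and below, $c_n$ is a positive constant that depends only on
$n$.

\begin{thm}\label{t1}
$\delta(n,d)\le (n-2)\,c_n\,d^{-1/(n-1)}$. That is, every irreducible curve
$C$ of geometric genus $g$ on a very general hypersurface of degree $d$ in
$\PP^n$ satisfies
\[
2g-2\ge \left(d-n-1-\frac{(n-2)\,c_n}{d^{1/(n-1)}}\right)\deg C .
\]
\end{thm}

For surfaces in $\PP^3$, for instance, the coefficient $d-5+1/d$ is replaced
by $d-4-c_3/\sqrt d$.

Let $S_e=H^0(\PP^n,\CO(e))$, let $H$ be the hyperplane class and let
\[
M_e=\ker\big(S_e\otimes\CO_{\PP^n}\to\CO_{\PP^n}(e)\big).
\]
The loss in Theorem \ref{tcl} comes from the twist by $H$ that is needed to
make $M_d$ nef on $\PP^n$. Our main observation is that a much smaller twist
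is enough on the hypersurface itself. We write $E\tw{\eps H}$ for the
$\BQ$-twist of a vector bundle $E$ by $\eps H$.

\begin{thm}\label{t2}
Let $n\ge 2$, let $d,e\ge 1$ and put $t=\min(d,e)$. If $X\subset\PP^n$ is a
general complex hypersurface of degree $d$, then $M_e|_X\tw{\eps H}$ is ample
for every rational $\eps\ge c_n t^{-1/(n-1)}$. This holds in particular when
the equation of $X$ is generic.
\end{thm}

We will see that the exponent $1/(n-1)$ here is the best possible.

Theorem \ref{t2} applies equally well to complete intersections, to
subvarieties of any dimension and to pairs. Let $1\le c\le n-1$ and $l\ge0$,
and let $F_1,\dots,F_{c+l}$ be a generic collection of forms in
$x_0,\dots,x_n$ of positive degrees $d_1,\dots,d_{c+l}$. Put
\begin{equation}\label{pair}
X=\{F_1=\dots=F_c=0\},\qquad D=X\cap\{F_{c+1}\cdots F_{c+l}=0\}.
\end{equation}
Then $X$ is smooth of dimension $m=n-c$, the divisor $D$ has simple normal
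crossings, and $K_X+D=\kappa H$ with $\kappa=\sum d_i-n-1$. Let
$t=\min_i d_i$ and fix a rational number
\begin{equation}\label{eta}
\eta\ge c_n t^{-1/(n-1)}.
\end{equation}

\begin{thm}\label{t3}
Let $(X,D)$ be as in \eqref{pair}, over $\BC$. Let $Y$ be a smooth projective
variety of dimension $k\ge1$ and let $f:Y\to X$ be a morphism that is
generically finite onto its image, with $f(Y)\not\subset D$. Let $\Delta$ be a
simple normal crossing divisor on $Y$ containing $f^{-1}(D)$. Then
\[
K_Y+\Delta-f^*(K_X+D)+(m-k)\,\eta\, f^*H
\]
is $\BQ$-linearly equivalent to an effective $\BQ$-divisor.
\end{thm}

Theorem \ref{t1} is the case $c=k=1$, $l=0$. For $D=0$ and with $1$ in place
of $\eta$, the statement is Ein's. Logarithmic versions of Theorem \ref{tcl}
on $\PP^n$ are due to Chen \cite{C2} and to Pacienza and Rousseau \cite{PR}.
Very general divisors on $B\times\PP^n$ are treated by Abe \cite{A}.

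\begin{thm}\label{t4}
Let $(X,D)$ be as in \eqref{pair}, over $K=\BC(B)$. Then
\[
\kappa\, h(P)\le N^{(1)}(D,P)+d_K(P)+m\eta\, h(P)+O(1)
\]
for all $P\in(X\setminus D)(\overline K)$, where $O(1)$ depends neither on
$P$ nor on its degree.
\end{thm}

\begin{cor}\label{c1}
Let $\eps>0$. If all the degrees $d_i$ exceed $(mc_n/\eps)^{n-1}$, then
Vojta's inequality \eqref{vojta} holds for the pair \eqref{pair} over $K$,
with no exceptional set other than $D$ and with no bound on the degree of
the points.
\end{cor}

The order of the quantifiers matters. We obtain \eqref{vojta} for each
$\eps$ in all sufficiently large degrees. Vojta's conjecture asks for all
$\eps$ on one fixed variety, and we do not prove that.

Section 2 proves Theorem \ref{t2} by degenerating $X$ to a reducible
hypersurface. Section 3 deduces Theorems \ref{t3} and \ref{t4} and ends with
the limits of the method.

We use the standard properties of ample $\BQ$-twisted bundles in
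characteristic zero \cite[Sections 6.1 and 6.2]{L}. Ampleness can be tested
on reduced irreducible components and after finite surjective pullback, and
it passes to extensions and exterior powers. If $E\tw{\eps H}$ is ample, then
$\Sym^aE\otimes\CO(a\eps H)$ is globally generated for all large and
divisible $a$.

\section{Proof of Theorem \ref{t2}}

Ampleness is an open condition, so one hypersurface of degree $d$ with the
required property is enough, and it may be as singular as we like. Ours will
be a union of images of $\PP^{n-1}$ under maps given by forms of large degree
$a$. On such a copy of $\PP^{n-1}$ the class $H$ is divisible by $a$, while
$M_e$ will need only a twist that is independent of $a$.

Specializing a hypersurface to the image of a general projection is a device
of Koll\'ar \cite{K}. Reducible specializations were used by Chen
\cite{C1,C2} to obtain bounds valid for all curves, and by Xie \cite{Xie} to
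obtain ampleness in all large degrees.

We first bound the fibers of a general map. The local part of the argument
is the classical fact that non-finite map germs have infinite codimension
(see \cite{T}).

\begin{prop}\label{p1}
There is an integer $\ell\ge n$, depending only on $n$, with the following
property. For every $a\ge\ell$, general forms $\phi_0,\dots,\phi_n$ of degree
$a$ define a finite morphism $\Phi_a:\PP^{n-1}\to\PP^n$ whose
scheme-theoretic fibers all have length at most $\ell$.
\end{prop}

\begin{proof}
Let $\CO=\BC[[z_1,\dots,z_{n-1}]]$, with maximal ideal $\fm$. For $j\ge1$ let
$J_j=(\fm/\fm^{j+1})^{\oplus n}$, and let $\Sigma_j\subset J_j$ be the closed
set of tuples $g=(g_1,\dots,g_n)$ with
\[
\dim\CO/((g)+\fm^{j+1})>j .
\]
If this dimension is at most $j$, then $(g)+\fm^i=(g)+\fm^{i+1}$ for some
$i\le j$, and $\fm^i\subset(g)$ by Nakayama's lemma. Hence a tuple
$g\in\fm^{\oplus n}$ has its $j$-jet in $\Sigma_j$ if and only if
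$\dim\CO/(g)>j$.

Put $j'=(j+1)^{n-1}$. By the last remark, the projection $J_{j'}\to J_j$
sends $\Sigma_{j'}$ into $\Sigma_j$. Given a $j$-jet, represent it by
polynomials $g_i$ of degree at most $j$, and add $z_i^{j+1}$ to $g_i$ for
$i\le n-1$. The $j$-jet is unchanged. The quotient of $\BC[z]$ by the new
polynomials is spanned by the monomials with all exponents at most $j$, so
the new tuple has colength at most $j'$ in $\CO$. Thus $\Sigma_{j'}$ contains
no fiber of $J_{j'}\to J_j$, and
\[
\codim\Sigma_{j'}>\codim\Sigma_j .
\]
Repeating this, we find $j$ with $\codim\Sigma_j\ge n$. Let $\ell=nj$ and
$a\ge\ell$.

General forms $\phi_0,\dots,\phi_n$ have no common zero, so they define a
finite morphism $\Phi_a$. Since $a\ge n$, forms of degree $a$ take independent
values at any $n+1$ distinct points. It is therefore a condition of
codimension $n^2$ that $n+1$ given points have the same image. The points
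depend on only $(n+1)(n-1)<n^2$ parameters. So every fiber of a general
$\Phi_a$ has at most $n$ points.

Now let $p\in\PP^{n-1}$, and suppose for instance that $\phi_0(p)\ne0$. The
fiber through $p$ is defined at $p$ by
$g_i=\phi_i/\phi_0-(\phi_i/\phi_0)(p)$, $1\le i\le n$. For fixed $\phi_0$, the
$j$-jet of $g$ is a surjective linear function of $(\phi_1,\dots,\phi_n)$,
because $a\ge j$. So it is a condition of codimension at least $n$ that the
fiber has length greater than $j$ at $p$. As $p$ depends on $n-1$ parameters,
this happens at no point for a general $\Phi_a$. Every fiber then has length
at most $nj=\ell$.
\end{proof}

Eisenbud and Harris \cite{EH} showed that the regularity of the high powers
of an ideal such as $(\phi_0,\dots,\phi_n)$ is governed by the fibers of the
associated morphism. The next proposition is a version of this principle in
which we keep track of how high the power must be.

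\begin{prop}\label{p2}
Let $a\ge\ell$ and let $\Phi=\Phi_a$ be general. If $e\ge n(n+1)a^{n-1}$, then
$\Phi^*M_e\otimes\CO_{\PP^{n-1}}(\ell)$ is globally generated. Consequently
$M_e\tw{\eps H}$ is ample on $\Phi(\PP^{n-1})$ for every rational
$\eps>\ell/a$.
\end{prop}

\begin{proof}
Let $R$ be the homogeneous coordinate ring of $\PP^{n-1}$, and let
$S=\BC[x_0,\dots,x_n]$ act on it by $x_i\mapsto\phi_i$. Consider the graded
$S$-modules
\[
W=\bigoplus_{i\ge0}R_{ai+\ell-1},\qquad Q=W/S\cdot W_0 .
\]
The sheaf associated to $W$ is $\Phi_*\CO(\ell-1)$. A finite scheme of length
at most $\ell$ imposes independent conditions on forms of degree $\ell-1$.
By Proposition \ref{p1} and Nakayama's lemma, $W_0$ therefore generates
$\Phi_*\CO(\ell-1)$ at every point. So $Q$ has finite length. We claim that
$Q_e=0$.

The general forms $\phi_1,\dots,\phi_n$ are a regular sequence in $R$. Hence
$R$ is free over $S'=\BC[x_1,\dots,x_n]$, with a homogeneous basis whose
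degrees are counted by the polynomial $(1+T+\dots+T^{a-1})^n$. Exactly
$\rho=a^{n-1}$ of these degrees are congruent to $\ell-1$ modulo $a$. Since
$0\le\ell-1<a$, the corresponding elements $w_1,\dots,w_\rho$ form an
$S'$-basis of $W$, and their degrees in $W$ lie between $0$ and $n-1$.

As an $S$-module, $W$ is presented by the generators $w_i$ and the relations
that express each $x_0w_i$ as an $S'$-linear combination of
$w_1,\dots,w_\rho$. To present $Q$ we add the relations $w_i=0$ for the
generators of degree $0$. All the relations have degree at most $n$, so the
entries of the presentation matrix are forms of degree at most $n$.

Let $I$ be the ideal of $\rho\times\rho$ minors of this matrix, that is, the
Fitting ideal of $Q$. It annihilates $Q$, it is generated by forms of degree
at most $n\rho$, and it has no zero in $\PP^n$ because $Q$ has finite length.
So $I$ contains a regular sequence of $n+1$ forms of degree $n\rho$, and hence
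all forms of degree greater than $(n+1)(n\rho-1)$. Since $Q$ is generated in
degrees at most $n-1$, and
\[
e-(n-1)>(n+1)(n\rho-1),
\]
we get $Q_e=0$, as claimed.

In other words, $S_e\otimes R_{\ell-1}\to R_{ae+\ell-1}$ is surjective. From
the exact sequence
\[
0\to\Phi^*M_e\to S_e\otimes\CO_{\PP^{n-1}}\to\CO_{\PP^{n-1}}(ae)\to0
\]
we obtain $H^1(\Phi^*M_e\otimes\CO(\ell-1))=0$. For $2\le i\le n-1$, the
group $H^i(\Phi^*M_e\otimes\CO(\ell-i))$ vanishes too, because
$H^{i-1}(\CO(ae+\ell-i))$ and $H^i(\CO(\ell-i))$ do. So $\Phi^*M_e$ is
$\ell$-regular in the sense of Castelnuovo and Mumford, and
$\Phi^*M_e\otimes\CO(\ell)$ is globally generated.

Finally, $\Phi^*(M_e\tw{\eps H})$ is the twist of this globally generated
bundle by $a\eps-\ell$ times the hyperplane class of $\PP^{n-1}$. It is ample
if $a\eps>\ell$. The last assertion follows because $\Phi$ is finite.
\end{proof}

To reach every degree $d$ we use a theorem of Wright \cite{W}: for $k\ge3$
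and $s$ sufficiently large in terms of $k$, every large integer $w$ can be
written as $a_1^k+\dots+a_s^k$ with positive integers $a_i$ satisfying
$a_i^k=w/s+o(w)$. We apply it with $k=n-1$ if $n\ge4$, and with $k=4$ if
$n=2$ or $3$. In either case we obtain an integer $s=s(n)$ such that every
large integer $w$ is a sum of $s$ perfect $(n-1)$-th powers, each at least
$w/2s$.

Suppose first that $t=\min(d,e)$ is large in terms of $n$, and put
\[
w=\left\lfloor\frac{t}{2n(n+1)}\right\rfloor,\qquad
A=\left(\frac{w}{2s}\right)^{1/(n-1)} .
\]
Then $A\ge\ell$. Since $d\ge w$, the number $d$ is a sum of integers in the
interval $[w,2w)$. Applying Wright's theorem to each of them, we get
\[
d=\sum_i a_i^{n-1},\qquad a_i\ge A,\qquad
n(n+1)a_i^{n-1}\le 2n(n+1)w\le e .
\]
The divisor $(\Phi_a)_*[\PP^{n-1}]$ on $\PP^n$ has degree $a^{n-1}$. So
\[
X_0=\sum_i(\Phi_{a_i})_*[\PP^{n-1}]
\]
is a hypersurface of degree $d$. Choose
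\[
c_n\ge 2\ell\,\big(8sn(n+1)\big)^{1/(n-1)} .
\]
As $w\ge t/(4n(n+1))$, there is a rational number $\eps_0$ with
$\ell/A<\eps_0\le c_nt^{-1/(n-1)}$. By Proposition \ref{p2},
$M_e\tw{\eps_0H}$ is ample on every reduced component of $X_0$, and hence on
$X_0$.

The universal hypersurface of degree $d$ and the bundle $M_e$ are defined
over $\BQ$. The points of $|\CO_{\PP^n_\BQ}(d)|$ over which $M_e\tw{\eps_0H}$
is ample on the fiber form an open set \cite[Th\'eor\`eme 4.7.1]{G}, and we
have just shown that it is not empty. So $M_e\tw{\eps_0H}$ is ample on a
general hypersurface and on every generic one. The same is then true for all
rational $\eps\ge\eps_0$.

Only finitely many values of $t$ remain. The bundle $M_e(1)$ is a quotient of
$S_{e-1}\otimes\Omega_{\PP^n}(2)$, so it is globally generated, and
$M_e\tw{\eps H}$ is ample on $\PP^n$ for $\eps>1$. We enlarge $c_n$ so that
$c_nt^{-1/(n-1)}>1$ for the remaining $t$. Theorem \ref{t2} is proved.

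Let us check that the exponent is optimal. Let $y$ be a point of a smooth
hypersurface $X$ of degree $d$. Evaluation of forms at $y$ gives a map
$M_e|_X\to\CO_X$. Its image is the ideal sheaf of $y$, because the forms of
degree $e$ that vanish at $y$ cut out $y$ as a scheme. If $M_e|_X\tw{\eps H}$
is nef, then $\eps H-E$ is nef on the blowup of $X$ at $y$, where $E$ is the
exceptional divisor. Hence $\eps^{n-1}d\ge1$.

\section{Canonical Degrees and Heights on Generic Complete Intersections}

We now use the variational method of Clemens, Ein and Voisin. It is
convenient to phrase it in terms of derivations of the ground field, since
the same computation then gives the height inequality. Bounding heights by
differentiating algebraic points is also classical; see \cite{V1}.

Let $B$ be either a point or a smooth projective curve, and let $K$ be its
function field. Let $v_1,\dots,v_N$ be the monomial basis of
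$V=\bigoplus_{i=1}^{c+l}S_{d_i}$ and write
\[
F=(F_1,\dots,F_{c+l})=\sum_{j=1}^N\alpha_jv_j .
\]
The $\alpha_j\in K$ are algebraically independent over $\BQ$. Choose an
effective divisor $Z$ on $B$ such that they are all sections of
$\CA=\CO_B(Z)$. If $B$ is a point, then $Z=0$.

On $B\times\PP^n$, let $\CE$ be the kernel of the map
\[
\begin{split}
\CO(1)^{\oplus(n+1)}\oplus(V\otimes\CA)\oplus\CO^{\oplus l}
&\longrightarrow\bigoplus_{i=1}^{c+l}\CA(d_i),\\
(\xi,G,\lambda)&\longmapsto
\Big(\sum_{j=0}^n\xi_j\frac{\partial F_i}{\partial x_j}+G_i-\lambda_iF_i\Big)_i .
\end{split}
\]
Here $\lambda=(\lambda_{c+1},\dots,\lambda_{c+l})$, and we set $\lambda_i=0$
for $i\le c$. The map is already surjective on the summand $V\otimes\CA$. So
$\CE$ is a vector bundle of rank $N+m+1$, with
\begin{equation}\label{det}
\det\CE=\CA^{\otimes(N-c-l)}(-\kappa),
\end{equation}
and there is an exact sequence
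\begin{equation}\label{ext}
0\to\bigoplus_{i=1}^{c+l}M_{d_i}\otimes\CA\to\CE\to
\CO(1)^{\oplus(n+1)}\oplus\CO^{\oplus l}\to0 .
\end{equation}

\begin{prop}\label{p3}
Let $\eta$ be as in \eqref{eta} and let $0\le p\le m$. There is a positive
integer $a$ with $a\eta\in\BZ$ such that
$\Sym^a(\bigwedge^p\CE)\otimes\CO(ap\eta)$ is globally generated on the
$K$-variety $X$.
\end{prop}

\begin{proof}
The case $p=0$ is trivial. Both $X$ and $\CE|_X$ are defined over
$\BQ(\alpha_1,\dots,\alpha_N)$, and this field can be embedded in $\BC$. Global
generation is not affected by field extensions, so we may assume that
$K=\BC$. Since $X$ lies on the generic hypersurface $F_1=0$, Theorem \ref{t2}
shows that every $M_{d_i}|_X\tw{\eta H}$ is ample. By \eqref{ext},
$\CE|_X\tw{\eta H}$ is ample. Hence so is $(\bigwedge^p\CE|_X)\tw{p\eta H}$.
\end{proof}

Next we produce vectors in $\CE$. Let $L\supset K$ be a field and let
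$x=(x_0,\dots,x_n)\in L^{n+1}$ represent an $L$-point of $X\setminus D$. We use
$x$ to trivialize $\CO(1)$ at this point. For a derivation $\partial$ of $L$,
which need not vanish on $\BC$, put
\[
\sigma(\partial)=\Big(\partial x,\ \sum_j(\partial\alpha_j)v_j,\
\Big(\frac{\partial(F_i(x))}{F_i(x)}\Big)_{i>c}\Big),
\qquad
\theta=\big(x,\,0,\,(d_i)_{i>c}\big).
\]
Both lie in the fiber of $\CE$. This follows from the chain rule, Euler's
formula and the equations $F_i(x)=0$ for $i\le c$. The map $\sigma$ is
$L$-linear. If $x$ is replaced by $ux$, then $\theta$ is unchanged and
$\sigma(\partial)$ becomes $\sigma(\partial)+(\partial u/u)\theta$. So an
exterior product of $\theta$ with vectors of the form $\sigma(\partial)$ does
not depend on the choice of $x$.

Suppose that the point extends to a map from the spectrum of a local ring
$\CO$, with fraction field $L$, to $B\times\PP^n$. Normalize $x$ so that its
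coordinates lie in $\CO$ and one of them is a unit. Then $\theta$ is a regular
section of the pullback of $\CE$. So is $\sigma(\partial)$, provided that
\begin{equation}\label{reg}
\partial\CO\subset\CO,\qquad
\partial\alpha_j\in\CA\otimes\CO,\qquad
\partial(F_i(x))\in F_i(x)\,\CO
\end{equation}
for all $j$ and all $i>c$.

\begin{proof}[Proof of Theorem \ref{t3}]
Here $B$ is a point and $L=\BC(Y)$. Since the $\alpha_j$ are algebraically
independent, there are derivations $\partial_1,\dots,\partial_N$ of $\BC$ with
$\partial_i\alpha_j=\delta_{ij}$. Extend them to $L$. For rational vector
fields $w_1,\dots,w_k$ on $Y$, put
\[
\omega(w_1\wedge\dots\wedge w_k)=
\theta\wedge\sigma(w_1)\wedge\dots\wedge\sigma(w_k)\wedge
\sigma(\partial_1)\wedge\dots\wedge\sigma(\partial_N).
\]
Two extensions of $\partial_i$ differ by a rational vector field, so $\omega$
does not depend on the extensions.

The map $\omega$ is not zero. Indeed, the $V$-component of
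$\sigma(\partial_i)$ is $v_i$, while those of $\theta$ and of the
$\sigma(w_j)$ vanish. Moreover, if the $w_j$ form a basis, then
$x,w_1x,\dots,w_kx$ are linearly independent, because $f$ is an immersion at
the general point.

Let $y\in Y$ be a closed point. Choose local coordinates
$z_1,\dots,z_k\in\CO_{Y,y}$ in which $\Delta$ is given by $z_1\cdots z_q=0$.
For $i>c$, the function $F_i(x)$ is a unit times a monomial in
$z_1,\dots,z_q$. Take the extensions of the $\partial_i$ that kill
$z_1,\dots,z_k$. They preserve $\BC[z_1,\dots,z_k]$. They also preserve
$\CO_{Y,y}$, which is a localization of an \'etale algebra over this ring.
So they satisfy \eqref{reg}. The same is true of the local generators
\[
z_1\frac{\partial}{\partial z_1},\ \dots,\ z_q\frac{\partial}{\partial z_q},\
\frac{\partial}{\partial z_{q+1}},\ \dots,\ \frac{\partial}{\partial z_k}
\]
of $T_Y(-\log\Delta)$. Thus $\omega$ is a nonzero map of vector bundles
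\[
\CO_Y(-K_Y-\Delta)\longrightarrow\textstyle\bigwedge^{N+k+1}f^*\CE .
\]
By \eqref{det}, exterior product with $\omega$ gives a nonzero map
\[
f^*\textstyle\bigwedge^{m-k}\CE\longrightarrow\CO_Y(K_Y+\Delta-\kappa f^*H).
\]
Take its $a$-th symmetric power, twist by $f^*\CO(a(m-k)\eta)$ and apply
Proposition \ref{p3} with $p=m-k$. The source is then globally generated, so
the target has a nonzero section. That is,
\[
a\big(K_Y+\Delta-\kappa f^*H+(m-k)\eta f^*H\big)
\]
is linearly equivalent to an effective divisor.
\end{proof}

To deduce Theorem \ref{t1}, take $c=1$ and $l=0$, and let $Y$ be the
normalization of $C$. Taking degrees, we get
\[
2g-2\ge\big(d-n-1-(n-2)\eta\big)\deg C
\]
for every rational $\eta\ge c_nd^{-1/(n-1)}$. Now let $\eta$ decrease to this
bound.

\begin{proof}[Proof of Theorem \ref{t4}]
Now $B$ is a curve. We first construct derivations
$\partial_1,\dots,\partial_N$ of $K$ that have bounded poles and satisfy
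$\partial_i\alpha_j=\delta_{ij}$.

A transcendence basis of $\BC$ over $\BQ$, together with one nonconstant
function on $B$, is a transcendence basis of $K$. The partial derivatives
with respect to this basis extend to derivations of $K$ that map $\BC$ into
$\BC$. The differentials $d\alpha_j$ are linearly independent in
$\Omega_{K/\BQ}$, so we can take the $\partial_i$ to be $K$-linear combinations
of finitely many of these partial derivatives.

Let $U\subset B$ be an affine open set, with $\CO(U)=\BC[u_1,\dots,u_q]$. A
derivation $\partial$ of $K$ that preserves $\BC$ maps $\CO(U)$ into the
finitely generated module $\CO(U)+\sum_j\CO(U)\,\partial u_j$. Hence, by
choosing $Z$ large enough at the outset, we may assume that
\begin{equation}\label{poles}
\partial_i(\CO_{B,b})\subset\CO_B(Z)_b\qquad\text{for all $i$ and all $b\in B$.}
\end{equation}
We may also assume that the equations \eqref{pair} define the closure of $D$
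over $B\setminus Z$. None of these choices depends on $P$.

Let $P$ be a point of degree $r$, with $L=K(P)=\BC(Y)$ and
$\varphi=(\pi,f):Y\to B\times\PP^n$. Each $\partial_i$ extends uniquely to $L$.
Then
\[
\omega=\theta\wedge\sigma(\partial_1)\wedge\dots\wedge\sigma(\partial_N)
\]
is a rational section of $\bigwedge^{N+1}\varphi^*\CE$. It is not zero, as we
see again from the $V$-components. Let $\Pi$ be its divisor of poles. We claim
that
\begin{equation}\label{claim}
\deg\Pi\le r\big(d_K(P)+N^{(1)}(D,P)+(N+1)\deg Z\big).
\end{equation}

Let $y\in Y$ lie over $b\in B$ with ramification index $e_y$. Let $\mu$ be the
multiplicity of $Z$ at $b$, and let $\tau$ be a uniformizer at $b$. The
completion of $\CO_{Y,y}$ is $\widehat\CO=\BC[[z]]$, with $z^{e_y}=\tau$. By
\eqref{poles}, the $\partial_i$ are continuous for the $\tau$-adic topology. So
they extend to $\BC((\tau))$, and then to $\BC((z))$ compatibly with their
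extensions to $L$. Write
\[
\tau^\mu\partial_i=\partial_i'+\beta_i\frac{d}{d\tau},\qquad
\beta_i=\tau^\mu\partial_i\tau\in\CO_{B,b}.
\]
The derivation $\partial_i'$ preserves $\BC[[\tau]]$ and kills $\tau$. It
therefore kills $z$ and preserves every fractional ideal of
$\widehat\CO=\BC[[\tau]][z]$. So it satisfies \eqref{reg}, and
$\sigma(\partial'_i)$ is regular. In the expansion of
\[
\tau^{N\mu}\omega=\theta\wedge\bigwedge_{i=1}^N
\big(\sigma(\partial_i')+\beta_i\,\sigma(d/d\tau)\big),
\]
the vector $\sigma(d/d\tau)$ occurs at most once in each nonzero term. Hence
the pole of $\tau^{N\mu}\omega$ is no worse than that of $\sigma(d/d\tau)$.

The derivation $z\,d/dz=e_yz^{e_y}\,d/d\tau$ preserves every fractional ideal,
so it satisfies \eqref{reg}. Thus $\sigma(d/d\tau)$ has a pole of order at most
$e_y$. If $\mu=0$ and $\varphi(y)$ is not on the closure of $D$, then the
$\alpha_j$ are regular and the $F_i(x)$, $i>c$, are units. In that case $d/dz$
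itself satisfies \eqref{reg}, and the order is at most $e_y-1$. So the
multiplicity of $\Pi$ at $y$ is at most
\[
\begin{cases}
e_y-1&\text{if $\mu=0$ and $\varphi(y)$ is not on the closure of $D$,}\\
(e_y-1)+1&\text{if $\mu=0$ and $\varphi(y)$ is on the closure of $D$,}\\
(e_y-1)+(N+1)\mu e_y&\text{if $\mu>0$.}
\end{cases}
\]
By Riemann--Hurwitz, $\sum_y(e_y-1)=r\,d_K(P)$. Summing over $y$ gives
\eqref{claim}.

Exterior product with $\omega$ is a nonzero map
\begin{equation}\label{last}
\varphi^*\textstyle\bigwedge^m\CE\longrightarrow
\varphi^*\det\CE\otimes\CO_Y(\Pi).
\end{equation}
By Proposition \ref{p3}, finitely many sections generate
$\Sym^a(\bigwedge^m\CE)\otimes\CO(am\eta)$ on $X$. There is an effective
divisor $Z'$ on $B$, independent of $P$, such that they extend to the closure
of $X$ in $B\times\PP^n$ after a twist by $\CO_B(Z')$. At least one of them has
nonzero image under the $a$-th symmetric power of \eqref{last}, twisted
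accordingly. So the line bundle
\[
\big(\varphi^*\det\CE\otimes\CO_Y(\Pi)\big)^{\otimes a}\otimes
f^*\CO(am\eta)\otimes\pi^*\CO_B(Z')
\]
has nonnegative degree. Dividing this degree by $ar$ and using \eqref{det} and
\eqref{claim}, we obtain
\[
\begin{split}
\kappa\,h(P)\le{}&N^{(1)}(D,P)+d_K(P)+m\eta\,h(P)\\
&+(2N+1)\deg Z+\frac{\deg Z'}{a}.
\end{split}
\]
The last two terms do not depend on $P$.
\end{proof}

Corollary \ref{c1} follows by taking a rational $\eta$ between
$c_nt^{-1/(n-1)}$ and $\eps/m$.

Two problems lie beyond this method. The first is the case $c=0$, that of a
generic divisor in $\PP^n$ itself. The restriction of $M_e$ to a line has
$\CO(-1)$ as a quotient, so Theorem \ref{t2} has no analogue on a variety that
contains a line. The second is to let $\eps$ tend to zero on a fixed $X$, for
instance by showing that $\delta(n,d)\le0$ for large $d$. We saw at the end of
Section 2 that $M_d|_X\tw{\eps H}$ is never nef for $\eps<d^{-1/(n-1)}$. So any
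further gain in the exponent must use more about the normal bundles of curves
than the fact that they are generically quotients of $M_d$.

\end{document}
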